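\documentclass[12pt, leqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\theoremstyle{plain}
\newtheorem{thmI}{Theorem}
\renewcommand{\thethmI}{\Roman{thmI}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{ques*}{Question}
\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\nat}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}

\title[$\exists$-defining valuations in positive characteristic]{Existentially defining valuations in function fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F/K$ be a function field in one variable of positive characteristic.
We show that a valuation ring of $F$ containing $K$ is existentially definable, in the language of rings with parameters, if and only if it has an existentially definable subset containing $K$.
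This condition holds whenever $K$ has finite transcendence degree over a finite or large field.
In particular, $K$ need not be large, and it may be any algebraically closed field of positive characteristic.
The main step is to prove that the transitive closure of an existentially definable relation on $F$ is existentially definable.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a field. A subset of $F^r$ is \emph{existentially definable}, or \emph{$\exists$-definable}, if it is the projection of the common zero set in some $F^{r+m}$ of finitely many polynomials over $F$.
These are the sets defined by existential formulas in the language of rings with parameters from $F$.
We study them when $F$ is a \emph{function field in one variable} over a field $K$, that is, a finite extension of a rational function field $K(T)$.

A field is \emph{large} if every curve over it with a smooth rational point has infinitely many rational points.
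Daans \cite[Theorem I]{Daa25b}, extending his work with Becher and Dittmann \cite{BDD}, proved that all valuation rings of $F$ containing $K$ are $\exists$-definable under two hypotheses: $K$ is large, and $K[\sqrt{-1}]$ is not algebraically closed.
In positive characteristic we replace both by a condition which is plainly necessary.

\begin{thmI}\label{TI:criterion}
Let $K$ be any field of positive characteristic, $F/K$ a function field in one variable, and $\mc O$ a valuation ring of $F$ containing $K$.
Then $\mc O$ is $\exists$-definable in $F$ if and only if there is an $\exists$-definable set $E$ with $K \subseteq E \subseteq \mc O$.
\end{thmI}

This condition can fail (Example \ref{E:fails}), and it is strictly weaker than the $\exists$-definability of $K$ in $F$ (Example \ref{E:weaker}).
We verify it for a wide class of base fields.

\begin{thmI}\label{TI:definability}
Let $K$ be a field of positive characteristic which has finite transcendence degree over a finite or large subfield.
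Let $F/K$ be a function field in one variable.
Then every valuation ring of $F$ containing $K$ is $\exists$-definable in $F$.
Moreover, a single existential formula $\psi(x,y)$ with parameters in $F$ defines each of these rings for a suitable value of $y$.
\end{thmI}

Theorem \ref{TI:definability} covers all algebraically closed fields of positive characteristic.
Together with \cite{Daa25b}, it therefore covers all large fields except the real closed ones and the algebraically closed ones of characteristic $0$.
It also covers arbitrary algebraic extensions of $\ff_p(s_1, \ldots, s_n)$, and divisorial valuations in any number of variables (Corollary \ref{C:divisorial}).

In positive characteristic the subject goes back to the work of Pheidas \cite{Phe91} and Videla \cite{Vid94} on rational function fields over finite fields.
Eisentr\"ager and Shlapentokh \cite{ES17} treated base fields not containing $\overline{\ff}_p$, where they define a subset of a valuation ring which is big enough to yield undecidability; see also \cite{Daa25a}.
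The norm equations, quadratic forms and central simple algebras used in \cite{ES17, BDD, Daa25b} give no information when $K$ is algebraically closed.
Very recently, Pasten and Vidaux \cite{PV26} showed that $\ff_q[T]$ is $\exists$-definable in global function fields with constant field $\ff_q$, for $q \equiv 3 \bmod 4$.
Fehm \cite[Corollary 1.5]{Feh26}, relying on a companion paper, showed that $K[T]$ is $\exists$-definable in $K(T)$ for every $K$ algebraic over $\ff_p$, which yields the valuation rings of $\overline{\ff}_p(T)$.
Both works rest on the finiteness of certain Tate--Shafarevich groups over global function fields.
Our argument needs no arithmetic information about $K$.

We deduce Theorems \ref{TI:criterion} and \ref{TI:definability} from a closure property of $\exists$-definable sets.
Over $\zz$ the same property is a consequence of the theorem of Davis, Putnam, Robinson and Matiyasevich.

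\begin{thmI}\label{TI:closure}
Let $F$ be a function field in one variable of positive characteristic.
The transitive closure of an $\exists$-definable relation $\rho \subseteq F^r \times F^r$ is $\exists$-definable.
\end{thmI}

To prove this, we view a finite sequence in $F$ as the list of coefficients of an additive polynomial, and we encode that polynomial by one element of $F$.
The polynomial can be evaluated from its code by a single Artin--Schreier equation.
This uses the congruence between an element and its Frobenius powers, on which Pheidas's method \cite{Phe91} is built.
A Pad\'e-type approximation argument shows that an element is a code as soon as it can be evaluated at two suitable arguments of large height.
Identities between codes are tested at such arguments too, as in Kronecker's substitution.
The inputs are the Riemann--Roch Theorem and the $\exists$-definability of Frobenius orbits from \cite{ES17}.

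The method has the following further application.

\begin{thmI}\label{TI:unions}
Let $F$ be a function field in one variable of positive characteristic, $\alpha \in F^k$, and $(\psi_i(x,y))_{i \in \nat}$ a computable sequence of existential formulas in the language of rings, with $x$ of length $r$ and $y$ of length $k$.
Then $\bigcup_{i} \{ x \in F^r \mid F \models \psi_i(x, \alpha) \}$ is $\exists$-definable.
\end{thmI}

We obtain nothing new in characteristic $0$, and the method cannot be carried over.
Koll\'ar \cite[Corollary 1]{Kol08} proved that $K[T]$ is not $\exists$-definable in $K(T)$ when $K$ is an uncountable large field of characteristic $0$.
As $K$ is $\exists$-definable in $K(T)$ by \cite{Koe02}, Theorems \ref{TI:closure} and \ref{TI:unions} fail for these fields.
By contrast, $K[T]$ is $\exists$-definable in $K(T)$ for every $K$ as in Theorem \ref{TI:definability}; see Theorem \ref{T:uniform} and Lemma \ref{L:large}.
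We have not been able to decide the following.

\begin{ques*}
Does the equivalence in Theorem \ref{TI:criterion} hold when $K$ has characteristic $0$ and $K[\sqrt{-1}]$ is not algebraically closed?
\end{ques*}

\section{Preliminaries on function fields and valuations}\label{S:prelim}

From now on, $F/K$ is a function field in one variable of characteristic $p > 0$.
The statement of Theorem \ref{TI:closure} does not involve $K$, so until its proof is complete we assume that $K$ is relatively algebraically closed in $F$.
We use the theory of divisors as in \cite[Chapter 1]{Sti09}, which is valid over an arbitrary base field.
We do not assume that $F/K$ is separable.

Let $\mf g$ be the genus of $F/K$ and $\mc V$ the set of valuations on $F$ with value group $\zz$ which are trivial on $K$.
For $w \in \mc V$, let $\mc O_w$ be its valuation ring and $\deg(w)$ the degree of its residue field over $K$.
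The product formula says that $\sum_w \deg(w) w(x) = 0$ for $x \in F^\times$.
The \emph{height} of $x \in F$ is
$$ h(x) = \sum_{w \in \mc V} \deg(w) \max\{0, -w(x)\} \in \nat. $$
It vanishes exactly on $K$.
Both $h(x \pm y)$ and $h(xy)$ are at most $h(x) + h(y)$, and $h(x^n) = nh(x)$ for $n \geq 1$.

\begin{lem}\label{L:roots}
If $z \in F$ is a root of a non-zero polynomial $\sum_{i=0}^m a_i Z^i \in F[Z]$, then $h(z) \leq \sum_i h(a_i)$.
\end{lem}
\begin{proof}
We may assume $a_m \neq 0$.
If $w(z) < 0$, then $w(a_m) + mw(z) \geq \min_i w(a_i) + (m-1)w(z)$.
Hence for every $w \in \mc V$ we have
$$ \max\{0, -w(z)\} \leq w(a_m) - \min_i w(a_i) \leq w(a_m) + \sum_i \max\{0, -w(a_i)\}. $$
Multiply by $\deg(w)$, sum over $w$, and apply the product formula to $a_m$.
\end{proof}

\begin{lem}\label{L:derivation}
There exist $t \in F \setminus K$, a $K$-derivation $\partial$ of $F$ with $\partial t = 1$, and an integer $c \geq 1$, such that for all $x \in F$ and $w \in \mc V$
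$$ w(t\partial x) \geq w(x) - c \quad\text{and}\quad \max\{h(\partial x), h(t \partial x)\} \leq 2h(x) + c. $$
\end{lem}
\begin{proof}
As $F/K$ is finitely generated and not algebraic, there is a non-zero $K$-derivation $\partial$ of $F$.
Choose $t$ with $\partial t \neq 0$ and rescale $\partial$ so that $\partial t = 1$.
The integral closures of $K[t]$ and $K[t^{-1}]$ in $F$ are finitely generated $K$-algebras, and each $\mc O_w$ is a localisation of one of them.
Let $z_1, \ldots, z_k$ be a list containing generators for both, and put $c_w = \max\{0, -w(\partial z_1), \ldots, -w(\partial z_k)\}$.
This is zero for almost all $w$.

By the product and quotient rules, $w(\partial x) \geq -c_w$ for $x \in \mc O_w$.
Writing $x \in F^\times$ as a unit times a power of a uniformiser, we obtain $w(\partial x) \geq w(x) - 1 - c_w$.
At a pole of $x$, this lower bound is at least $2w(x) - c_w$.
It follows that $c = 1 + h(t) + \sum_w \deg(w) c_w$ is as required.
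\end{proof}

We fix such $t$, $\partial$ and $c$, as well as a power $q$ of $p$ with $q \geq \max\{6, 2c\}$.
Let $F^{(q)}$ be the subfield of $q$-th powers in $F$.
Since $\partial t \neq 0$, the element $t$ is not a $p$-th power, so it has degree $q$ over $F^{(q)}$.
We put
$$ \wp(y) = y^q - y \quad\text{and}\quad G = tF^{(q)} + \wp(F). $$
Both $\wp(F)$ and $G$ are $\exists$-definable additive subgroups of $F$.

\begin{lem}\label{L:anisotropy}
Let $x, y \in F$ and $Y = tx^q + y^q$.
\begin{enumerate}
\item The elements $x$ and $y$ are determined by $Y$, and $h(x), h(y) \leq h(Y)$.
\item If $w \in \mc V$ and $w(y) < 0$, then $w(tx^q + \wp(y)) \leq \frac{q}{2} w(y)$.
\item If $tx^q \in \wp(F)$, then $x = 0$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $x^q = \partial Y$ and $y^q = Y - t\partial Y$.
By Lemma \ref{L:derivation}, the integers $h(x)$ and $h(y)$ are at most $(3h(Y) + c)/q < h(Y) + 1$. This proves (1).

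The same lemma gives $qw(y) \geq w(Y) - c$.
If $w(y) < 0$, then
$$ w(Y) \leq qw(y) + c \leq \tfrac{q}{2} w(y) < w(y). $$
Thus $w(tx^q + \wp(y)) = w(Y - y) = w(Y)$, which proves (2).

For (3), choose $y$ with $tx^q + \wp(y) = 0$.
By (2) it has no poles, so $y \in K$.
Applying $\partial$ yields $x^q = 0$.
\end{proof}

The next proposition is the key step.
Its hypothesis makes $Y$ very close to an element of $tF^{(q)} + F^{(q)}$ at all poles of $\eta$, and we show that $Y$ then belongs to this set.

\begin{prop}\label{P:approximation}
Let $Y, \eta \in F$ with $h(\eta) > 3\mf g + h(t) + h(Y)$.
If $\eta^{q^2} Y \in G$, then $Y \in tF^{(q)} + F^{(q)}$.
\end{prop}
\begin{proof}
Write $\eta^{q^2} Y = tx^q + \wp(y)$, and set $\xi_0 = y/\eta^q$ and $\xi_1 = x/\eta^q$.
Let $P = \sum_w n_w w$ be the pole divisor of $\eta$, of degree $d = h(\eta)$.
Put $\mu_w = \min\{0, w(t), w(Y)\}$.

Suppose that $n_w > 0$.
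Then $w(y) \geq -2qn_w + \mu_w$: this is trivial if $w(y) \geq 0$, and otherwise it follows from Lemma \ref{L:anisotropy}(2).
Since $Y - \xi_0^q - t\xi_1^q = -y/\eta^{q^2}$ and $q \geq 6$, we obtain
\begin{equation}\label{eq:close}
w(Y - \xi_0^q - t\xi_1^q) \geq (q^2 - 2q)n_w + \mu_w \geq 4qn_w + \mu_w.
\end{equation}

Let $\mc A$ be the adele space of $F/K$, and $\mc A(-P)$ the subspace of adeles $(a_w)_w$ with $w(a_w) \geq n_w$ for all $w$.
By \cite[Theorem 1.5.4]{Sti09}, the $K$-dimension of $H = \mc A/(\mc A(-P) + F)$ is the index of speciality of $-P$, which is $d + \mf g - 1$.
On the other hand, the Riemann--Roch space $L(3P)$ has dimension at least $3d + 1 - \mf g > 2(d + \mf g - 1)$.
Let $\varepsilon$ be the adele which is $1$ at the poles of $\eta$ and $0$ elsewhere.
The $K$-linear map
$$ L(3P) \to H \times H : \beta \mapsto (\beta\xi_0\varepsilon, \beta\xi_1\varepsilon) $$
then has a non-zero element $\beta$ in its kernel.
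So there are $\alpha_0, \alpha_1 \in F$ with
$$ w(\beta\xi_i - \alpha_i) \geq n_w \text{ if } n_w > 0, \qquad w(\alpha_i) \geq 0 \text{ if } n_w = 0. $$
Consider
\begin{align*}
\Delta &= \beta^q Y - \alpha_0^q - t\alpha_1^q \\
&= \beta^q(Y - \xi_0^q - t\xi_1^q) + (\beta\xi_0 - \alpha_0)^q + t(\beta\xi_1 - \alpha_1)^q.
\end{align*}
We have $w(\Delta) \geq qn_w + \mu_w$ for every $w \in \mc V$.
For $n_w = 0$ this follows from the first expression.
For $n_w > 0$ it follows from the second, using \eqref{eq:close} and $w(\beta) \geq -3n_w$.
Since
$$ \sum_w \deg(w)(qn_w + \mu_w) \geq qd - h(t) - h(Y) > 0, $$
the product formula forces $\Delta = 0$.
Hence $Y = t(\alpha_1/\beta)^q + (\alpha_0/\beta)^q$.
\end{proof}

\section{Additive polynomials over function fields}

Let $R$ be Ore's ring \cite{Ore33} of twisted polynomials $f = \sum_k c_k \tau^k$ with $c_k \in F$, where $\tau a = a^q \tau$ for $a \in F$.
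It is a domain, and it acts on $F$ by $f(z) = \sum_k c_k z^{q^k}$, so that $(fg)(z) = f(g(z))$.
Let $R_n$ be the set of elements of degree at most $n$ in $\tau$.
For $f = \sum_{k=0}^n c_k\tau^k \in R_n$ we define the \emph{code of $f$ of level $n$} as
$$ [f]_n = \sum_{k=0}^n (tc_k^q)^{q^{n-k}} \in F. $$
With the conventions $R_{-1} = \{0\}$ and $[0]_{-1} = 0$, we have for $n \geq 0$
\begin{equation}\label{eq:recursion}
[f]_n = tc_n^q + \bigl([f - c_n\tau^n]_{n-1}\bigr)^q.
\end{equation}

\begin{lem}\label{L:codes}
An element $f \in R_n$ is determined by $n$ and $[f]_n$, and each of its coefficients has height at most $h([f]_n)$.
\end{lem}
\begin{proof}
Use \eqref{eq:recursion}, Lemma \ref{L:anisotropy}(1) and induction on $n$.
\end{proof}

\begin{prop}\label{P:evaluation}
For $n \in \nat$, $f \in R_n$ and $x, z \in F$ we have
$$ f(z) = x \enspace\Leftrightarrow\enspace z^{q^{n+1}}[f]_n - tx^q \in \wp(F). $$
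\end{prop}
\begin{proof}
Modulo $\wp(F)$, each element of $F$ is congruent to its $q$-th power. Hence
$$ z^{q^{n+1}}[f]_n = \sum_{k=0}^n \bigl(t(c_k z^{q^k})^q\bigr)^{q^{n-k}} \equiv \sum_{k=0}^n t(c_k z^{q^k})^q = t f(z)^q. $$
The condition on the right therefore says that $t(f(z) - x)^q \in \wp(F)$.
Now apply Lemma \ref{L:anisotropy}(3).
\end{proof}

\begin{prop}\label{P:recognition}
Put $N = 3\mf g + 3h(t) + 2$, and let $n \in \nat$ and $Y \in F$.
Then $Y = [f]_n$ for some $f \in R_n$ if and only if $z^{q^{n+1}} Y \in G$ for each of the four elements
$$ z = t^i u^{Nq^2} \quad\text{with } i \in \{0, 2\} \text{ and } u \in \{t, Y\}. $$
\end{prop}
\begin{proof}
The condition is necessary by Proposition \ref{P:evaluation}.
For the converse, choose $u \in \{t, Y\}$ of maximal height and put $\eta = u^N$.
Then $h(\eta) > 3\mf g + 3h(t) + h(Y)$.
We prove the following by induction on $m \in \nat$; the case $m = n+1$ gives the result.
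\begin{quote}
If $h(Y') \leq h(Y)$, and $z^{q^m} Y' \in G$ for both $z \in \{\eta^{q^2}, t^2\eta^{q^2}\}$, then $Y' = [f]_{m-1}$ for some $f \in R_{m-1}$.
\end{quote}

Let $m = 0$.
By Proposition \ref{P:approximation}, both $Y'$ and $t^2Y'$ lie in $tF^{(q)} + F^{(q)}$.
As $1, t, t^2, t^3$ are linearly independent over $F^{(q)}$, it follows that $Y' = 0$.

Let $m > 0$.
Proposition \ref{P:approximation}, with $\eta^{q^m}$ in place of $\eta$, gives $Y' = ta^q + (Y'')^q$ for some $a, Y'' \in F$.
By Lemma \ref{L:anisotropy}(1) we have $h(Y'') \leq h(Y)$.
For both values of $z$,
$$ z^{q^m} Y' = t(z^{q^{m-1}} a)^q + (z^{q^{m-1}} Y'')^q \equiv z^{q^{m-1}} Y'' \pmod G. $$
By induction $Y'' = [g]_{m-2}$ for some $g \in R_{m-2}$.
Then $Y' = [g + a\tau^{m-1}]_{m-1}$ by \eqref{eq:recursion}.
\end{proof}

We will need to multiply sequences entry by entry.
For $f = \sum c_k\tau^k$ and $g = \sum d_k\tau^k$ in $R_n$, define
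$$ f \odot g = \sum_{k=0}^n c_k d_k \tau^k \quad\text{and}\quad f \star_n g = \sum_{k=0}^n c_k d_{n-k}^{q^k} \tau^k. $$
We also put $\mathbf 1_n = 1 + \tau + \ldots + \tau^n$ and $\sigma_n(g) = \mathbf 1_n \star_n g$.
The next lemma expresses $\star_n$ through the multiplication of $R$, and $\odot$ through $\star_n$.

\begin{lem}\label{L:products}
Let $e, f, g \in R_n$.
\begin{enumerate}
\item For $z \in F$, the coefficient of $\tau^n$ in the product $f \cdot z \cdot g \in R$ is $(f \star_n g)(z)$.
\item We have $e = f \odot g$ if and only if $\sigma_n(\sigma_n(e)) = \sigma_n(\sigma_n(f)) \star_n \sigma_n(g)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from $c_k\tau^k \cdot z \cdot d_j\tau^j = c_k d_j^{q^k} z^{q^k} \tau^{k+j}$.
For (2), note that the coefficient of $\tau^{n-k}$ in $\sigma_n(g)$ is $d_k^{q^{n-k}}$.
Hence $f \star_n \sigma_n(g) = \sum c_k d_k^{q^n}\tau^k$.
Taking $f = \mathbf 1_n$, we see that $\sigma_n \circ \sigma_n$ raises each coefficient to the power $q^n$.
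The equation in (2) thus says that the coefficients of $e$ and of $f \odot g$ have the same $q^n$-th powers.
\end{proof}

\begin{lem}\label{L:testing}
Let $e, f, g \in R_n$ have codes $Y_1, Y_2, Y_3$, of arbitrary levels.
Let $e'$ be one of $f + g$, $fg$ and $f \star_n g$.
If $e(z) = e'(z)$ for each of the four elements
$$ z = u^{4q^{3n}} \quad\text{with } u \in \{t, Y_1, Y_2, Y_3\}, $$
then $e = e'$.
\end{lem}
\begin{proof}
Put $Q = q^n$, so that $n + 1 \leq Q$.
Let $M \geq 1$ be the largest height among $t, Y_1, Y_2, Y_3$.
By Lemma \ref{L:codes}, the coefficients of $e$, $f$ and $g$ have height at most $M$.
The coefficients of $fg$ are sums of terms $c_k d_j^{q^k}$ of height at most $2QM$, with at most $Q^2$ terms altogether, and the same holds for $f \star_n g$.
In all three cases, the heights of the coefficients of $e' - e$ therefore add up to at most $2Q^3M + QM \leq 3Q^3M$.
One of the four elements $z$ has height $4Q^3M$, so $e' - e = 0$ by Lemma \ref{L:roots}.
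\end{proof}

\section{Existential definability in function fields}

We rely on the following result, which holds without restriction on $K$ or $p$.
It is proved in \cite[Section 5]{ES17}; see also \cite[Theorem 1.7]{Daa25a}.

\begin{thm}[Eisentr\"ager--Shlapentokh]\label{T:Frobenius}
The set $\Pi = \{(x, x^{p^s}) \mid x \in F,\ s \in \nat\}$ is $\exists$-definable in $F$.
\end{thm}

A standard argument synchronises the exponents; compare \cite[Lemma 2.3]{Feh26}.

\begin{lem}\label{L:synchronised}
The set $\{(t^{q^n}, z, z^{q^n}) \mid n \in \nat,\ z \in F\}$ is $\exists$-definable.
\end{lem}
\begin{proof}
We claim that $(u, z, z')$ has the form $(t^{p^n}, z, z^{p^n})$ if and only if $\Pi$ contains
$$ (t, u), \quad (z, z'), \quad (tz, uz') \quad\text{and}\quad ((t+1)z, (u+1)z'). $$
Necessity is clear.
Conversely, let $a_0, a_1, a_2, a_3$ be powers of $p$ which witness these four conditions. We may assume $z \neq 0$.
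Then
$$ t^{a_0 - a_2} = z^{a_2 - a_1} \quad\text{and}\quad (t+1)^{a_0 - a_3} = z^{a_3 - a_1}. $$
If $a_2 = a_0$, then $z' = z^{a_0}$.
Otherwise, take $w \in \mc V$ with $w(t) > 0$.
The first equation gives $w(z) \neq 0$.
As $w(t+1) = 0$, the second gives $a_3 = a_1$, and then $a_0 = a_3$.
So again $z' = z^{a_0}$, which proves the claim.

Write $q = p^\nu$.
Applying this relation $\nu$ times with the same $u = t^{p^n}$, once starting from $t$ and once from $z$, yields $t^{q^n}$ and $z^{q^n}$.
\end{proof}

We represent $n \in \nat$ by $t^{q^n}$, and $f \in R$ by any pair $(t^{q^n}, [f]_n)$ with $n \in \nat$ and $f \in R_n$.
Elements of $F$ represent themselves.
By Lemma \ref{L:codes}, a pair represents at most one element of $R$.
A relation between elements of $F$, $\nat$ and $R$ will be called \emph{existential} if the set of all tuples representing its members is $\exists$-definable in $F$.
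The sets $\nat$ and $R$ are existential, by Lemma \ref{L:synchronised} and Proposition \ref{P:recognition}.
Hence existential relations are closed under conjunction, disjunction, and existential quantification over $F$, $\nat$ and $R$.

\begin{prop}\label{P:interpretation}
The following relations in $m, n \in \nat$, $x, z \in F$ and $e, f, g \in R$ are existential:
\begin{enumerate}
\item $m \leq n$, \quad $m = n + 1$, \quad $x = z^{q^n}$, \quad $x = f(z)$;
\item $e = f + g$, \quad $e = fg$, \quad $e = f$;
\item $f = x$, \quad $f = \tau^n$, \quad $f \in R_n$, \quad $f = \mathbf 1_n$;
\item $x$ is the coefficient of $\tau^n$ in $f$;
\item $e, f, g \in R_n$ and $e = f \star_n g$;
\item $e, f, g \in R_n$ and $e = f \odot g$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The first relation says that $(t^{q^m}, t^{q^n}) \in \Pi$, and the second that $t^{q^m} = (t^{q^n})^q$.
For the others use Lemma \ref{L:synchronised} and Proposition \ref{P:evaluation}.

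(2) Given representing pairs, we ask for some $n$ which is at least each of the three levels and for which $e(z) = f(z) + g(z)$, respectively $e(z) = f(g(z))$, holds at the four elements $z$ of Lemma \ref{L:testing}.
This condition is existential by (1), and by that lemma it defines the required relation.
For equality take $g = 0$.

(3) The element $x \in R_0$ is represented by $(t, tx^q)$, and $\tau^n$ by $(t^{q^n}, t)$.
We have $f \in R_n$ if and only if $f$ equals an element represented by a pair with first entry $t^{q^n}$.
Finally, $f = \mathbf 1_n$ if and only if $f\tau + 1 = f + \tau^{n+1}$.

(4) This says that $f\tau = e + x\tau^{n+1} + g\tau^{n+2}$ for some $e \in R_n$ and $g \in R$.

(5) By Lemmas \ref{L:products}(1) and \ref{L:testing}, the equation holds if and only if $e(z)$ is the coefficient of $\tau^n$ in $f \cdot z \cdot g$ for the four elements $z$ of Lemma \ref{L:testing}.
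This is existential by (1)--(4).

(6) This follows from (3), (5) and Lemma \ref{L:products}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{TI:closure}]
Choose polynomials $P_1, \ldots, P_l$ over $F$ such that $(a, a') \in \rho$ if and only if there is $y \in F^m$ with $P_j(a, a', y) = 0$ for all $j$.
The set $R_n$, with the operations $+$ and $\odot$ and the map $x \mapsto x\mathbf 1_n$, is a commutative $F$-algebra.
Taking coefficients identifies it with the product algebra $F^{n+1}$.

For $a, a' \in F^r$, consider the following condition: there exist $n \in \nat$ and tuples $f, g \in (R_n)^r$ and $e \in (R_n)^m$ such that
\begin{enumerate}
\item[(a)] $P_j(f, g, e) = 0$ in this algebra, for $1 \leq j \leq l$;
\item[(b)] $f_i + a_i'\tau^{n+1} = a_i + g_i\tau$ in $R$, for $1 \leq i \leq r$.
\end{enumerate}
This condition is existential by Proposition \ref{P:interpretation}.
Let $f^{[k]}, g^{[k]} \in F^r$ be the tuples of coefficients of $\tau^k$ in $f$ and $g$.
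An $e$ satisfying (a) exists if and only if $(f^{[k]}, g^{[k]}) \in \rho$ for $0 \leq k \leq n$.
Condition (b) says that $f^{[0]} = a$, that $f^{[k+1]} = g^{[k]}$ for $0 \leq k < n$, and that $g^{[n]} = a'$.
So the condition defines the transitive closure of $\rho$.
\end{proof}

A family $(E_y)_{y \in F^k}$ of subsets of $F$ is called $\exists$-definable if $\{(x, y) \mid x \in E_y\}$ is $\exists$-definable.

\begin{cor}\label{C:generated}
Let $(E_y)_y$ be an $\exists$-definable family of subsets of $F$, and let $B_y$ be the subring generated by $E_y$.
The rings $B_y$, their fields of fractions, and their integral closures in $F$ form three $\exists$-definable families.
\end{cor}
\begin{proof}
Consider the $\exists$-definable relation which leads from $(a, b, y)$ to $(a + b, 1, y)$, and to $(a, bx, y)$ for each $x \in E_y$.
In characteristic $p$, the ring $B_y$ consists of the non-empty sums of (possibly empty) products of elements of $E_y$.
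Hence $a \in B_y$ if and only if a chain leads from $(0, 1, y)$ to $(a, 1, y)$, and Theorem \ref{TI:closure} applies.
The statement on fields of fractions follows at once.

An element $x \in F^\times$ is integral over $B_y$ if and only if $x \in B_y[x^{-1}]$.
This is an existential condition on $(x,y)$, by the first statement applied to the family $(E_y \cup \{z\})_{y, z}$.
\end{proof}

We now drop the assumption that $K$ is relatively algebraically closed in $F$, and write $\tilde K$ for its relative algebraic closure.
The valuation rings of $F$ containing $K$ are those containing $\tilde K$, namely $F$ and the rings $\mc O_v$ for $v \in \mc V$.
For $\pi \in F \setminus \tilde K$, the local ring
$$ K[\pi]_{(\pi)} = \{ a/(1 + \pi b) \mid a, b \in K[\pi] \} $$
has integral closure $\bigcap_{w(\pi) > 0} \mc O_w$ in $F$.
By the Riemann--Roch Theorem, each $v \in \mc V$ is the only zero of some $\pi \in F \setminus \tilde K$.
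For this $\pi$, the integral closure is $\mc O_v$.

\begin{proof}[Proof of Theorem \ref{TI:criterion}]
If $\mc O$ is $\exists$-definable, take $E = \mc O$.
Conversely, let $E$ be given.
We may assume that $\mc O = \mc O_v$ with $v \in \mc V$.
Choose $\pi$ with $v$ as its only zero, and let $B \subseteq \mc O_v$ be the ring generated by $E \cup \{\pi\}$.
By Corollary \ref{C:generated} it is $\exists$-definable, and hence so is the ring $B' = \{a/(1 + \pi b) \mid a, b \in B\}$.
Since $K[\pi]_{(\pi)} \subseteq B' \subseteq \mc O_v$, the integral closure of $B'$ in $F$ is $\mc O_v$.
We conclude by applying Corollary \ref{C:generated} again.
\end{proof}

\begin{thm}\label{T:uniform}
Suppose that there is a set $E \subseteq \tilde K$ which is $\exists$-definable in $F$ and such that $\tilde K$ has finite transcendence degree over $\ff_p(E)$.
Then $\tilde K$ and all finitely generated $\tilde K$-subalgebras of $F$ are $\exists$-definable.
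Furthermore, there are existential formulas $\psi(x,y)$ and $\chi(x,y)$ with parameters in $F$ such that, for all $\pi \in F \setminus \tilde K$,
$$ \psi(F, \pi) = \bigcap_{w(\pi) > 0} \mc O_w \quad\text{and}\quad \chi(F, \pi) = \bigcap_{w(\pi) \geq 0} \mc O_w. $$
\end{thm}
\begin{proof}
After adding finitely many elements to $E$, we may assume that $\tilde K$ is algebraic over $\ff_p(E)$.
It is then the integral closure of $\ff_p(E)$ in $F$, so it is $\exists$-definable by Corollary \ref{C:generated}.
By the same corollary, the rings $\tilde K[y_1, \ldots, y_k]$ form an $\exists$-definable family for each $k$.
Hence so do the sets $\{a/(1 + \pi b) \mid a, b \in \tilde K[\pi],\ 1 + \pi b \neq 0\}$.
The two displayed rings are the integral closures of $\tilde K[\pi]_{(\pi)}$ and $\tilde K[\pi]$, and we apply the corollary once more.
\end{proof}

For large fields, a suitable set $E$ is supplied by an argument of Koenigsmann \cite[Theorem 2]{Koe02}, which we recall.

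\begin{lem}\label{L:large}
There is a set $E \subseteq \tilde K$ which is $\exists$-definable in $F$ and such that $\ff_p(E)$ contains every large subfield of $K$.
\end{lem}
\begin{proof}
Let $\overline K$ be the algebraic closure of $K$ inside an algebraic closure of $F$.
Choose $m$ prime to $p$ such that the genus $(p-1)(m-1)/2$ of the curve $Y^p - Y = X^m$ exceeds the genus of $F\overline K/\overline K$.
Put
$$ E = \{x \in F \mid \exists y \in F : y^p - y = x^m\}. $$
An element of $E \setminus \tilde K$ would give an embedding of the function field of this curve over $\overline K$ into $F\overline K$.
This is impossible, since over $\overline K$ the genus cannot drop in a finite extension.
So $E \subseteq \tilde K$.

Let $K_1 \subseteq K$ be large and $a \in K_1$.
The curve over $K_1$ given by $Y^p - Y = X^m$ and $Z^p - Z = (aX)^m$ is finite \'etale over the $X$-line and contains the origin.
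By largeness it has a $K_1$-point $(x,y,z)$ with $x \neq 0$.
Then $x, ax \in E$, whence $a \in \ff_p(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TI:definability}]
By Lemma \ref{L:large}, Theorem \ref{T:uniform} applies.
Its formula $\psi(x, \pi)$ defines $\mc O_v$ when $v$ is the only zero of $\pi$.
To include the trivial valuation ring $F$, replace $\psi(x,y)$ by $\psi(x,y) \vee y = 0$.
\end{proof}

\begin{cor}\label{C:divisorial}
Let $K_1$ be a finite or large field of positive characteristic, and $F/K_1$ a finitely generated extension of transcendence degree $n \geq 1$.
Let $\mc O \supseteq K_1$ be a valuation ring of $F$ whose residue field has transcendence degree $n - 1$ over $K_1$.
Then $\mc O$ is $\exists$-definable in $F$.
\end{cor}
\begin{proof}
Choose $s_1, \ldots, s_{n-1} \in \mc O$ with algebraically independent residues over $K_1$.
Then $K = K_1(s_1, \ldots, s_{n-1})$ lies in $\mc O$, and Theorem \ref{TI:definability} applies to $F/K$.
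\end{proof}

As is remarked in \cite{Daa25b}, some hypothesis on $K$ is unavoidable.

\begin{exa}\label{E:fails}
Let $K = \ff_p(s_1, s_2, \ldots)$ be purely transcendental and $F = K(T)$.
Any finite subset of $F$ is fixed, for $n$ large enough, by the automorphism which sends $s_n$ to $s_n/T$ and fixes the other generators.
This automorphism does not preserve the $T$-adic valuation ring, which is therefore not definable by any first-order formula.
\end{exa}

\section{Application to computable unions}

Theorem \ref{TI:closure} lets an existential formula follow a computation of unbounded length, with elements of $R$ serving as memory.

\begin{proof}[Proof of Theorem \ref{TI:unions}]
We can effectively rewrite each $\psi_i$, in a way valid over every field, as $\exists z \bigwedge_j P_{ij}(x, y, z) = 0$ with polynomials $P_{ij}$ over $\zz$.
Consider a device with two stacks of elements of $F$, initially filled with zeros.
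It can move the top entry of either stack to the other, and it can apply the following instructions to the first stack:
\begin{itemize}
\item push $1$, a coordinate of $x$ or $\alpha$, or a freely chosen element of $F$;
\item duplicate the top entry, or exchange the two top entries;
\item replace the two top entries by their difference, or by their product;
\item remove the top entry, which is permitted only if that entry is $0$.
\end{itemize}
Moves, exchanges and duplication suffice to copy any entry to the top.
We can thus compute from $i$ a word $\omega_i$ in these finitely many instructions which pushes values for $z$ and then, for each $j$, evaluates $P_{ij}(x, \alpha, z)$ and removes the result.
This word can be carried out, for some choice of the pushed values, if and only if $F \models \psi_i(x, \alpha)$.

Counter machines compute all computable functions \cite{Min61}.
Hence there is a non-deterministic machine with finitely many states and counters which chooses $i$, computes a number encoding $\omega_i$, carries out $\omega_i$ on the stacks letter by letter, and then accepts.
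It can accept $x$ precisely when $x$ lies in the given union.

A configuration consists of $x$, the state, the counter values and the two stacks.
We store a state or counter value $j$ as $t^j$.
Changing a counter by one is then multiplication by $t^{\pm 1}$, and testing it for zero is comparison with $1$.
We store a stack with entries $c_0, c_1, \ldots$, read from the top, as $\sum c_k\tau^k \in R$.
Pushing $a$ replaces $f$ by $a + f\tau$, and popping is the inverse relation.
By Proposition \ref{P:interpretation}, one step of the machine is described by an $\exists$-definable relation on the representing tuples.
The set of $x$ for which an accepting configuration can be reached is therefore $\exists$-definable by Theorem \ref{TI:closure}.
\end{proof}

We use this to show that the condition in Theorem \ref{TI:criterion} cannot be replaced by the $\exists$-definability of $K$, even if $\mc O \neq F$ and $K = \tilde K$.

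\begin{exa}\label{E:weaker}
Let $p$ be odd and $K_0 = \ff_p(s)$.
Let $A$ be the elliptic curve $y^2 = x^3 + sx^2 + x$ over $K_0$.
Its $j$-invariant is transcendental over $\ff_p$, so $\operatorname{End}(A) = \zz$.
The point $(0,0)$ has order $2$ and induces a homomorphism
$$ K_0^\times/K_0^{\times 2} = H^1(K_0, \zz/2\zz) \to H^1(K_0, A), $$
whose kernel is finite by the Mordell--Weil Theorem.
After omitting finitely many of them, the monic irreducible polynomials $a_1, a_2, \ldots \in \ff_p[s]$ thus give $\ff_2$-linearly independent classes $\xi_1, \xi_2, \ldots$ in $H^1(K_0, A)$.
As in \cite[Example X.3.7]{Sil09}, the torsor $X_i$ with class $\xi_i$ has the affine equation
$$ a_i W^2 = a_i^2 - 2sa_i Z^2 + (s^2 - 4)Z^4. $$
Put $V_n = X_1 \times \cdots \times X_n$, $K = \bigcup_n K_0(V_n)$ and $F = K(A)$.
Let $v$ be the valuation at the origin of $A$. Its residue field is $K$.

We claim that every $K$-point of $V_n$ is generic over $K_0$.
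Such a point is a rational map $V_m \dashrightarrow V_n$ for some $m \geq n$.
A rational map between torsors under abelian varieties is a morphism, and it is equivariant for a homomorphism of these abelian varieties.
Here the homomorphism $A^m \to A^n$ is an integer matrix $(b_{ij})$, and equivariance gives $\sum_j b_{ij}\xi_j = \xi_i$.
The first $n$ columns are thus congruent to the identity matrix modulo $2$.
So the homomorphism is surjective, which proves the claim.

As $V_n$ is proper, each of its $F$-points specialises at $v$ to a $K$-point.
By the claim, each $F$-point therefore induces an embedding $K_0(V_n) \to \mc O_v$.
Let $E$ be the union of the images of all these embeddings, for all $n$. Then $K \subseteq E \subseteq \mc O_v$.
The set $E$ consists of the quotients $P(u)/Q(u)$, where $u \in F^{2n}$ solves the first $n$ affine equations above, and $P, Q$ are polynomials over $\ff_p[s]$ with $Q(u) \neq 0$.
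Enumerating the triples $(n, P, Q)$, we see from Theorem \ref{TI:unions} that $E$ is $\exists$-definable.
By Theorem \ref{TI:criterion}, so is $\mc O_v$.

On the other hand, the automorphism $(a, u) \mapsto (a, u + a)$ of $A \times X_n$ induces an automorphism of $F$ which does not preserve $K$.
It fixes any given finite subset of $F$ once $n$ is large enough.
Hence $K$ is not even first-order definable in $F$.
\end{exa}

\begin{thebibliography}{Daa25b}

\bibitem[BDD23]{BDD} K.~J. Becher, N. Daans and P. Dittmann, \emph{Uniform existential definitions of valuations in function fields in one variable}, arXiv:2311.06044.

\bibitem[Daa25a]{Daa25a} N. Daans, \emph{Decidability of polynomial equations over function fields in positive characteristic}, arXiv:2509.02290.

\bibitem[Daa25b]{Daa25b} N. Daans, \emph{Existentially defining valuations in function fields over large fields}, arXiv:2512.04896.

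\bibitem[ES17]{ES17} K. Eisentr\"ager and A. Shlapentokh, \emph{Hilbert's Tenth Problem over function fields of positive characteristic not containing the algebraic closure of a finite field}, J. Eur. Math. Soc. 19 (2017), 2103--2138.

\bibitem[Feh26]{Feh26} A. Fehm, \emph{Existential definability in $\mathbb F_p(t)$}, arXiv:2612.11560.

\bibitem[Koe02]{Koe02} J. Koenigsmann, \emph{Defining transcendentals in function fields}, J. Symbolic Logic 67 (2002), 947--956.

\bibitem[Kol08]{Kol08} J. Koll\'ar, \emph{Diophantine subsets of function fields of curves}, Algebra Number Theory 2 (2008), 299--311.

\bibitem[Min61]{Min61} M. Minsky, \emph{Recursive unsolvability of Post's problem of ``tag'' and other topics in theory of Turing machines}, Ann. of Math. 74 (1961), 437--455.

\bibitem[Ore33]{Ore33} O. Ore, \emph{On a special class of polynomials}, Trans. Amer. Math. Soc. 35 (1933), 559--584.

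\bibitem[PV26]{PV26} H. Pasten and X. Vidaux, \emph{Diophantine sets over global function fields}, arXiv:2611.31218.

\bibitem[Phe91]{Phe91} T. Pheidas, \emph{Hilbert's tenth problem for fields of rational functions over finite fields}, Invent. Math. 103 (1991), 1--8.

\bibitem[Sil09]{Sil09} J.~H. Silverman, \emph{The Arithmetic of Elliptic Curves}, 2nd ed., Springer, 2009.

\bibitem[Sti09]{Sti09} H. Stichtenoth, \emph{Algebraic Function Fields and Codes}, 2nd ed., Springer, 2009.

\bibitem[Vid94]{Vid94} C.~R. Videla, \emph{Hilbert's tenth problem for rational function fields in characteristic $2$}, Proc. Amer. Math. Soc. 120 (1994), 249--253.

\end{thebibliography}
\end{document}
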